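\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\F{{\mathcal F}}
\def\eps{\varepsilon}

\begin{document}
\title[Decomposition into peakons for the $b$-family]{Decomposition into peakons for the Holm--Staley $b$-family of equations, with application to asymptotic stability and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $b>1$, every solution of the $b$-family with a finite non negative momentum density converges to a sum of peakons in each region $x>\theta t$, $\theta>0$, and on the whole line in time average. Convergence on the whole line without averaging holds for generic data. It holds for all data if and only if $b=2$ or $b=3$. We deduce the asymptotic stability of peakons and of trains of peakons for all $b>1$, and we show that almost localized solutions must be peakons exactly when $b>1$.
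\end{abstract}
\maketitle

\section{Introduction}
The $b$-family of Holm and Staley \cite{HS} is
\begin{equation}\label{by}
y_t+uy_x+bu_xy=0,\qquad y=u-u_{xx},\qquad (t,x)\in\R^2 .
\end{equation}
Its integrable members are the Camassa--Holm equation ($b=2$) and the Degasperis--Procesi equation ($b=3$). For every $b$, its weak form
$$u_t+uu_x+\partial_x(1-\partial_x^2)^{-1}\Bigl(\frac b2u^2+\frac{3-b}2u_x^2\Bigr)=0$$
has the peakon solutions $c\varphi(x-ct)$, where $\varphi(x)=e^{-|x|}$. The simulations of \cite{HS} suggest that for $b>1$ peakons are stable and emerge from general data.

Orbital stability of the peakon was proved by Constantin and Strauss \cite{CS} for $b=2$ and by Lin and Liu \cite{LL} for $b=3$. For these two values and $y\ge0$, Molinet \cite{M1,M2} proved asymptotic stability by the method of Martel and Merle \cite{MM}. His key step is a rigidity theorem for almost localized solutions. In \cite{M2} it is extended to other values of $b$ under an assumption of uniform exponential decay. Recently Chen and Qiao \cite{CQ} proved orbital stability in $H^1\cap L^1$ for all $b>1$ and $y\ge0$.

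For large data, the decomposition into peakons was obtained by inverse spectral methods: by Eckhardt and Teschl \cite{ET} for $b=2$, and by Lundmark and Szmigielski \cite{LS} for finite sums of peakons when $b=3$. Decay in certain regions is studied in \cite{ACKM,Ho}. We know of no earlier asymptotic stability result for the peakon when $b\notin\{2,3\}$, and of no decomposition of general data when $b\ne2$.

We work in the class
$$Y_+=\{u\in H^1(\R):\ u-u_{xx}\text{ is a finite non negative measure}\},$$
which is a closed subset of $W^{1,1}(\R)$. Data in $Y_+$ give global solutions in $Y_+$, and $P=\frac12\int u\,dx=\frac12y(\R)$ is conserved. All solutions below are of this type.

\begin{theorem}\label{main}
Let $b>1$ and $u_0\in Y_+$. There exist $N\in\{0,1,\dots,\infty\}$, $N$ speeds $c_1\ge c_2\ge\dots>0$ with $\sum c_j\le P$, and $C^1$-functions $x_j$ with $\dot x_j\to c_j$ and $x_j-x_{j+1}\to+\infty$ as $t\to+\infty$, such that
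$$w(t)=u(t)-\sum_j c_j\varphi(\cdot-x_j(t))$$
satisfies, for every $\theta>0$ and every function $a(t)=o(\sqrt t)$,
\begin{gather}
\lim_{t\to+\infty}\|w(t)\|_{(W^{1,1}\cap H^1)((-\infty,a(t))\cup(\theta t,+\infty))}=0,\label{cv}\\
\lim_{T\to+\infty}\frac1T\int_0^T\|w(t)\|_{H^1(\R)}^2\,dt=0.\label{mean}
\end{gather}
If $u_0\neq0$ and $\liminf_{x\to+\infty}x\,y_0((x,+\infty))=0$, then $N\ge1$.
\end{theorem}

We call the decomposition \emph{complete} if $w(t)\to0$ in $(W^{1,1}\cap H^1)(\R)$. This is equivalent to $\sum c_j=P$. One would expect it to be always true. The next result shows that this expectation singles out the integrable equations.

\begin{theorem}\label{whole}
Let $b>1$.
\begin{enumerate}
\item The decomposition is complete for all $u_0$ in a dense $G_\delta$ subset of $Y_+$, for the $W^{1,1}$ topology.
\item If $b\in\{2,3\}$, it is complete for every $u_0\in Y_+$.
\item If $b\notin\{2,3\}$, there is $u_0\in Y_+$ with $N=0$ and $\limsup_{t\to+\infty}\|u(t)\|_{L^\infty}>0$.
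\end{enumerate}
\end{theorem}

Thus for $b\notin\{2,3\}$ neither the average in \eqref{mean} nor the tail condition in Theorem \ref{main} can be dropped. Near a peakon or a train, we obtain asymptotic stability.

\begin{theorem}\label{train}
Let $b>1$, $\gamma_1>\dots>\gamma_n>0$ and $\eps>0$. There is $\delta>0$ such that if $u_0\in Y_+$ satisfies
$$\Bigl\|u_0-\sum_{j=1}^n\gamma_j\varphi(\cdot-z_j^0)\Bigr\|_{L^1}\le\delta,\qquad z_j^0-z^0_{j+1}\ge1/\delta,$$
then $\inf_{z\in\R^n}\|u(t)-\sum\gamma_j\varphi(\cdot-z_j)\|_{W^{1,1}}\le\eps$ for all $t\geq 0$, and Theorem \ref{main} holds with $N\ge n$ and $\sum_{j\le n}|c_j-\gamma_j|+\sum_{j>n}c_j\le\eps$.
\end{theorem}

\begin{definition}
A solution is \emph{$Y$-almost localized} if the family $\{y(t,\cdot+x(t))\}_{t\in\R}$ is tight for some function $x(\cdot)$. Unlike \cite{M2}, we require nothing of $\dot x$.
\end{definition}

\begin{theorem}\label{rigid}
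If $b>1$, every non zero $Y$-almost localized solution is a peakon. This fails for every $b\le1$, even if $\inf\dot x>0$ and $u(t,\cdot+x(t))$ decays exponentially, uniformly in time.
\end{theorem}

\begin{remark}
The endpoint $b=1$ must therefore be removed from \cite[Theorem 1.1]{M2} (arXiv version). A factor $b-1$ is missing there in the derivative of the jump of $u_x$.
\end{remark}

\begin{remark}
For $b\notin\{2,3\}$ we do not know whether the decomposition is complete for every compactly supported $y_0$.
\end{remark}

Section \ref{s2} collects the well-posedness results and two monotonicity lemmas. Theorem \ref{main} is proved in Section \ref{s3}, Theorems \ref{train} and \ref{rigid} in Section \ref{s4}, and Theorem \ref{whole} in Section \ref{s5}. The appendix contains the proofs of the main almost monotonicity result and of two lemmas on collisions.

\section{Global well-posedness and monotonicity formulas}\label{s2}

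\begin{proposition}[{\cite[Propositions 2.1 and 2.2]{M2}}]\label{wp}
Each $u_0\in Y_+$ gives a unique solution $u\in C(\R;W^{1,1}\cap H^1)$ that is bounded in $Y_+$. It conserves $P$, and it is smooth if $u_0\in H^\infty$. If data in $Y_+$ converge in $W^{1,1}$, then the solutions converge in $W^{1,1}\cap H^1$ and their momenta converge tightly, locally uniformly in time.
\end{proposition}

The equation is invariant under $u\mapsto u(-t,-x)$ and $u\mapsto\lambda u(\lambda t,x)$. Unless stated otherwise $b>1$. We set $k=b-1$ and $p=y/2$, so that $u=\varphi*p$ and $|u_x|\le u\le P=p(\R)$. We call a solution \emph{smooth} if it lies in $H^\infty$ and $p>0$ everywhere. Convolving the data with Gaussians approximates any non zero solution by smooth ones. Put
$$L(x)=\int_{(-\infty,x]}e^{x'-x}dp(x'),\quad R(x)=\int_{(x,\infty)}e^{x-x'}dp(x'),\quad \mu(x)=p((x,\infty)).$$
For $x\le x'$ we have
\begin{equation}\label{comp}
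0\le L(x')-e^{x-x'}L(x)\le p((x,x'])\le e^{x'-x}R(x).
\end{equation}
For smooth solutions $u=L+R$ and $u_x=R-L$. With $D=\partial_t+u\partial_x$, \eqref{by} gives
$$p_t+(up+kLR)_x=0,\qquad D\mu=kLR.$$
Along characteristics the mass element $dp$ grows at the rate $k(L-R)$. For bounded Lipschitz $g$,
\begin{equation}\label{weak}
\frac d{dt}\int g\,dp=\int g_t\,dp+\int g_x(up+kLR)\,dx .
\end{equation}
Since $\int(up+kLR)\le bP^2$, the function $t\mapsto\int g\,dp$ is Lipschitz for every solution.

To set aside the peakons that have already been found, we use a \emph{cut}. This is a Lipschitz function $\zeta(t)$, or $\zeta\equiv+\infty$. We attach to it
\begin{gather*}
\chi=(1-e^{x-\zeta})_+,\qquad\tilde p=\chi p,\qquad \mu_*(t)=\int(1-\chi)\,dp,\qquad\ell(t)=L(t,\zeta(t)),\\
V(x)=\int\min(1,e^{x'-x})\,d\tilde p(x'),\qquad G(x)=\int(1-e^{x-x'})_+\,d\tilde p(x'),
\end{gather*}
and $E(t)=(\|\dot\zeta\|_\infty+(2k+3)P)\,\ell(t)$. If $\zeta\equiv+\infty$, then $\tilde p=p$ and $\mu_*=\ell=E=0$. Let $\tilde R,\tilde\mu$ be the functions $R,\mu$ of the measure $\tilde p$. Then $G_x=-\tilde R$ and
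\begin{equation}\label{tilde}
\tfrac12\tilde\mu(x+1)\le G(x)\le\tilde\mu(x),\qquad \mu-\mu_*\le\tilde\mu,\qquad \mu-\mu_*\ge\tilde\mu-\ell\ \text{ on }(-\infty,\zeta].
\end{equation}
The next lemma is in the spirit of the monotonicity formulas of \cite{MM,M2}.

\begin{lemma}\label{mono}
For smooth solutions, $|\dot\mu_*|\le E$ and
\begin{gather}
\dot\mu_*\le-\dot\zeta\ell+(k+2)\int_{x<\zeta}e^{x-\zeta}\bigl[R(\zeta)+p((x,\zeta])\bigr]dp(x),\label{left}\\
G_t\le(k+2)V\tilde R+E.\label{right}
\end{gather}
For any solution, $|\mu_*(t_2)-\mu_*(t_1)|\le\int_{t_1}^{t_2}E$. Moreover, if $Y(t)$ is affine and $\dot Y>(k+2)V(t,Y(t))$ on $[t_1,t_2]$, then
\begin{equation}\label{line}
G(t_2,Y(t_2))\le G(t_1,Y(t_1))+\int_{t_1}^{t_2}E .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{weak}, $\dot\mu_*=-\dot\zeta\ell+\int_{x<\zeta}e^{x-\zeta}(up+kLR)$. By Fubini's theorem,
$$\int_{x<\zeta}e^{x-\zeta}LR\,dx=\int_{x<\zeta}e^{x-\zeta}\Bigl(\int_x^\zeta R\Bigr)dp,\qquad\int_{x<\zeta}e^{x-\zeta}L\,dp=\int_{x<\zeta}e^{x-\zeta}p((x,\zeta])\,dp.$$
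Since $u\le P$ and $\int R=P$, we get $|\dot\mu_*|\le E$. Since $R(x)$ and $\int_x^\zeta R$ are at most $R(\zeta)+p((x,\zeta])$, we get \eqref{left}.

The function $G$ vanishes for $x\ge\zeta$. For $x<\zeta$, we use \eqref{weak} and drop the non positive term containing $\chi_x$:
$$G_t(x)\le|\dot\zeta|\ell+\int_x^\zeta e^{x-x'}\chi\,(up+kLR)\,dx'.$$
We have $0\le(R-\tilde R)(x')\le Pe^{x'-\zeta}$ and $e^{x'-\zeta}L(x')\le\ell$. So replacing $R$ by $\tilde R$, also in $u=L+R$, costs at most $bP\ell$. For $x<x'<\zeta$, the quantities $L(x')$, $\tilde R(x')$ and $\int_x^{x'}L$ are at most $L(x)+p((x,\zeta])\le V(x)+\ell$. Fubini's theorem then gives \eqref{right}.

The last assertions follow by approximation. Under tight convergence $\mu_*$, $V$ and $G$ are continuous, and $\ell$ is upper semicontinuous.
\end{proof}

\begin{lemma}\label{virial}
For every bounded open interval $I$, $\int_0^\infty\!\int_Iu\,dp\,dt\le P|I|$. If $T_i\to+\infty$ and $a_i=o(\sqrt{T_i})$, then $p(T_i,(-\infty,a_i))\to0$.
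\end{lemma}

\begin{proof}
The first claim follows from \eqref{weak} with $g_x=1_I$ and Fatou's lemma. Splitting $I$ into intervals of length at most one gives $p(I)^2\le e(|I|+1)\int_Iu\,dp$.

Suppose that $p(T,(-\infty,a))\ge2m>0$, and choose $B$ with $p(0,(-\infty,-B])\le m$. By \eqref{weak}, the mass of any left half-line is non increasing. Hence $p(t,(-B,a))\ge m$ on $[0,T]$, and $Tm^2\le eP(a+B+1)^2$. This proves the second claim.
\end{proof}

\section{Decomposition into peakons}\label{s3}

\subsection{An almost monotonicity result}
Let $\zeta$ be a cut on $[t_0,T]$ and let $0<2\eta<P-\mu_*(t_0)$. We locate the front of $\tilde p$ by averaged quantiles. Set $\nu=\mu-\mu_*(t_0)$, $X(t,m)=\inf\{x:\nu(t,x)\le m\}$ and
$$z(t)=\frac1\eta\int_\eta^{2\eta}X(t,m)\,dm,\qquad\bar z(t)=\frac4\eta\int_{\eta/2}^{3\eta/4}X(t,m)\,dm .$$
For smooth solutions $X_t=(u+kLR/p)(X)$. Hence
\begin{equation}\label{zdot}
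\dot{\bar z}=\frac4\eta\int_{\eta/2}^{3\eta/4}u(X)\,dm+\frac{4k}\eta\int_{X(3\eta/4)}^{X(\eta/2)}LR\,dx,
\end{equation}
and similarly for $z$. Both curves are thus Lipschitz, with a constant that depends only on $b,P,\eta$. Fix $A\ge9$ with $(k+2)e^{-A}\le1/4$, let $\psi(s)=\min(1,(A+3-s)_+)$, and define
\begin{gather*}
f(t,x)=\int_{-\infty}^x\Bigl(1-\frac\nu\eta\Bigr)_+dx',\qquad\F(t)=\int f^k\,\psi(x-z)\,dp,\\
W(t,x)=\int_{x'<x}(1-e^{x'-x})^k\,dp(x'),\qquad\Gamma=P-\mu_*(t_0)-W .
\end{gather*}

\begin{proposition}\label{key}
There are $K\ge4$ and $C$, depending only on $b$, with the following property. Assume that
$$P\sup_{[t_0,T]}\ell<\frac{\eta^2}{100},\qquad\eps:=G(t_0,z(t_0)+A)+\int_{t_0}^TE<\frac\eta{100},\qquad V(t_0,z(t_0))>K\eta,$$
and set $\varrho=(\eps+\F(t_0))/\eta$. Then on $[t_0,T]$:
\begin{enumerate}
\item[(a)] $\dot{\bar z}\ge10(k+2)\eta$ and $z\le\bar z\le z+A+1\le\zeta-3$;
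\item[(b)] $G(t,z+A)+\F(t)\le C\varrho\eta$ and $\Gamma(t,\bar z(t))\ge(1-C\varrho^{1/b})\,\Gamma(t_0,\bar z(t_0))$;
\item[(c)] if $B\ge B_0(b,P,\eta)$ and $J\subset\R\setminus\{0\}$ is compact, then
$$\int_{t_0}^T\Bigl(L(t,\bar z-B)+\tilde p(t,\bar z+J)^2+|\dot{\bar z}-u(t,\bar z)|^b\Bigr)dt\le C(b,P,\eta,B,J).$$
\end{enumerate}
\end{proposition}

The proof is in the appendix. It builds on the work of Chen and Qiao \cite{CQ}. The function $W$ is their left moment, and they proved that it decreases along characteristics. They also estimate in turn the incoming mass, a right moment, and the left moment about a displaced point. Their argument concerns solutions close to one peakon. Here the mass behind the front is arbitrary, other peakons may lie ahead of it, and we obtain the dissipation bound (c), which yields convergence.

\subsection{Emergence of a peakon}
We call a cut on a half-line $[t_0,\infty)$ \emph{quiet} if $\ell$ is integrable and tends to $0$. Let $K'=1000K$.

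\begin{lemma}\label{emerge}
Let $\zeta$ be a quiet cut. Assume that for some $t_0$, $a_0$ and $\rho>0$,
\begin{equation}\label{trigger}
\int_{t_0}^\infty E\le\rho,\quad P\sup_{t\ge t_0}\ell\le\rho^2,\quad G(t_0,a_0)\le\rho,\quad V(t_0,a_0)\ge K'\rho .
\end{equation}
Then there are $c>0$, a $C^1$-function $x(\cdot)$ with $\dot x\to c$ and $\zeta-x\to+\infty$, and a quiet cut $\zeta'\le\zeta$ with $\zeta'-x$ bounded, such that $((\chi-\chi')p)(t,\cdot+x(t))\to c\delta_0$ tightly. Primes refer to the objects attached to $\zeta'$.
\end{lemma}

\begin{proof}
\emph{Choice of $\eta$.} We work at time $t_0$. Let $a_j=a_0-jA$ and $\rho_j=1000^j\rho$. Splitting the integral at $a_j+1$ gives
$$V(a_{j-1})\le e^{1-A}V(a_j)+2G(a_j).$$
So the inequality $V(a_j)\ge K'\rho_j$ propagates as long as $G(a_j)\le\rho_j$. Since $V\le P$, there is a first $j$ with $G(a_{j+1})>\rho_{j+1}$. Take $\eta=300\rho_j$. By \eqref{tilde}, $\nu(a_j-A)>2\eta$ and $\nu(a_j+1)<\eta$, so $a_j-A\le z\le a_j+1$. Hence $G(z+A)\le\rho_j$ and $V(z)\ge V(a_j)/e>K\eta$. Proposition \ref{key} therefore applies for every $T$.

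\emph{The new cut.} Take $B\ge B_0+1$ with $Pe^{-B}\le\eta$, and set $\zeta'=\bar z-B$. A Lipschitz function in $L^1$ or $L^2$ of a half-line tends to $0$. We apply this to integrals of Lipschitz weights against $p$. Then (c) shows that $\zeta'$ is quiet, and that $\tilde p(t,\bar z+J)\to0$ for every compact $J\subset\R\setminus\{0\}$.

\emph{No mass remains between $\bar z$ and $\zeta$.} For $x\ge\bar z+B$ we have $V\le Pe^{-B}+\tilde\mu(\bar z)<5\eta$. By (a), the line $Y(t)=\bar z(T)+B-5(k+2)\eta(T-t)$ stays in this region for $t\le T$. For fixed $t_1$, $Y(t_1)\to+\infty$ as $T\to\infty$. So \eqref{line} gives $\limsup_TG(T,\bar z(T)+B)\le\int_{t_1}^\infty E$ for every $t_1$. Hence $\tilde\mu(t,\bar z+B+1)\to0$.

\emph{Convergence.} The measure $(\chi-\chi')p\le\tilde p$ has mass at most $\ell'$ to the left of $\zeta'$. By the above it concentrates at $\bar z$. Its total mass $\mu_*'-\mu_*$ has a limit $c$ by Lemma \ref{mono}. Since $\mu'_*\ge\mu(\zeta')\ge\mu_*(t_0)+\eta/2$, we have $c>0$. For large $t$, $\ell\ge\frac c2e^{\bar z-1-\zeta}$, so $\zeta-\bar z\to+\infty$. It follows that $u(t,\bar z)\to c$. By (c), $\bar z(t+s)-\bar z(t)\to cs$ locally uniformly in $s$. We take $x(t)=\int_{-1/2}^{1/2}\bar z(t+s)\,ds$ for large $t$.
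\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Let $\zeta$ be a quiet cut for which \eqref{trigger} never holds. Given $\rho>0$, choose $t_1$ and $Y_1$ with
$$\int_{t_1}^\infty E\le\rho/4,\qquad P\sup_{t\ge t_1}\ell\le\rho^2,\qquad G(t_1,Y_1)\le\rho/4 .$$
For $t\ge t_1$, the inequality $G\le\rho$ implies $V<K'\rho$. By \eqref{line} and continuity, $G\le\rho/2$ along the half-line of slope $(k+2)K'\rho$ issued from $(t_1,Y_1)$. Therefore
\begin{equation}\label{slow}
\tilde\mu\bigl(t,Y_1+1+(k+2)K'\rho(t-t_1)\bigr)\le\rho,\qquad t\ge t_1 .
\end{equation}
Since $\rho$ is arbitrary, $\tilde\mu(t,\theta t)\to0$ for every $\theta>0$.

We start from $\zeta_0\equiv+\infty$ and apply Lemma \ref{emerge} as many times as possible, say $N$ times. This gives speeds $c_j$, cuts $\zeta_j$ and curves $x_j$, which we extend to all $t\ge0$. We have $\sum c_j\le P$ and $x_j-x_{j+1}\to+\infty$, so $c_j\ge c_{j+1}$. For finite $n\le N$,
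\begin{equation}\label{dec}
w(t)=\varphi*\tilde p_n(t)-\sum_{j>n}c_j\varphi(\cdot-x_j(t))+o(1)\quad\text{in }(W^{1,1}\cap H^1)(\R),
\end{equation}
and the mass of $\tilde p_n$ tends to $P-\sum_{j\le n}c_j$. As $\int w=2(P-\sum c_j)$, completeness is indeed equivalent to $\sum c_j=P$.

Fix $\theta>0$. Take $n=N$ if $N<\infty$. Otherwise take $n$ so large that $c_n<\theta/2$ and the sum in \eqref{dec} is as small as we wish. In both cases $\tilde\mu_n(t,\theta t/2)\to0$. Together with Lemma \ref{virial}, applied to $a(t)+t^{1/4}$, this gives \eqref{cv}. Moreover, for $0<t\le T$,
$$\|\varphi*\tilde p_n\|_{H^1}^2\le2\int u\,d\tilde p_n\le2\int_{(0,\theta T)}u\,dp+2P\bigl(p(t,(-\infty,0])+\tilde\mu_n(t,\theta t/2)\bigr).$$
By Lemma \ref{virial}, the mean of the right-hand side over $[0,T]$ is at most $2P\theta+o(1)$. This gives \eqref{mean}.

Finally assume the tail condition and $N=0$. Then \eqref{slow} holds for $\zeta_0$ with $t_1=0$ and $\rho=4\mu(0,Y_1)+Y_1^{-2}$. Let $Y_1\to+\infty$ along a sequence with $\rho Y_1\to0$, and put $T=Y_1/\rho$. At time $T$, all the mass but $\rho$ lies to the left of $CY_1=o(\sqrt T)$. Lemma \ref{virial} forces $P=0$. \qed

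\section{Asymptotic stability of trains of peakons and rigidity}\label{s4}

\subsection{Proof of Theorem \ref{train}}
As in \cite{MMT}, we control the mass to the right of each wave. Assume first that $u$ is smooth. Let $\eta=\gamma_n/(2K)$. Fix $B$ with $e^B\ge2b$ and $(k+2)Pe^{1-B}\le\gamma_n/4$, and then a small $\rho>0$. Below, $C$ does not depend on $\rho$ or $\delta$, and $o(1)$ tends to $0$ with $\delta$, uniformly in time. Since $p\ge0$, the hypothesis implies that $p(0)$ has mass $\gamma_j+o(1)$ within $o(1)$ of $z_j^0$, and mass $o(1)$ elsewhere.

Let $\zeta_0\equiv+\infty$. Define $z_j,\bar z_j,\F_j,\Gamma_j$ from the cut $\zeta_{j-1}$ with $t_0=0$, and set $\zeta_j=\bar z_j-B$ and $I_j=[\bar z_j-\rho,\bar z_j+\rho]$. Consider an interval $[0,T]$ on which
\begin{equation}\label{boot}
p(t,I_j)\ge\gamma_j-\rho,\qquad\bar z_j-\bar z_{j+1}\ge1/(2\delta)\qquad\text{for all }j.
\end{equation}
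The mass outside the $I_j$ is at most $C\rho$, so the quantiles in \eqref{zdot} lie in $I_j$. Hence $|\dot{\bar z}_j-\gamma_j|\le C\rho$, and $\bar z_j-\bar z_{j+1}\ge\delta^{-1}-1+\theta t$ for some fixed $\theta>0$. We also have $R(\zeta_j)\le Pe^{1-B}+C\rho$, and $p((x,\zeta_j])\le C\rho$ for $x$ to the right of $I_{j+1}$ (for all $x$ if $j=n$). So \eqref{left} gives $\dot\mu_{*,j}\le-\frac{\gamma_n}2\ell_j+o(1)e^{-\theta t}$, and
\begin{equation}\label{upper}
\mu_{*,j}(t)+\frac{\gamma_n}2\int_0^t\ell_j\le\gamma_1+\dots+\gamma_j+o(1).
\end{equation}

We show by induction that $\sup\ell_j+\int_0^T\ell_j=o(1)$. This is trivial for $j=0$. If it holds for $j-1$, Proposition \ref{key} applies to $\zeta_{j-1}$ with $\varrho=o(1)$. It gives $P-W(t,\bar z_j)\ge\gamma_1+\dots+\gamma_j-o(1)$. With $\alpha=e^{x-\bar z_j}$,
\begin{align*}
\mu_{*,j}-P+W(\bar z_j)&=\int_{x<\bar z_j}\bigl[\min(1,e^B\alpha)-1+(1-\alpha)^k\bigr]dp\\
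&\ge\frac{\ell_j}2+\int_{\zeta_j}^{\bar z_j}(1-\alpha)^kdp .
\end{align*}
Comparison with \eqref{upper} proves the claim for $j$. It also shows that $p([\zeta_j,\bar z_j-\rho])=o(1)$ and $\mu_{*,j}=\gamma_1+\dots+\gamma_j+o(1)$.

Since $f\ge\rho/4$ to the right of $I_j$, part (b) shows that $\tilde p_{j-1}$ has mass $o(1)$ there. So $(\chi_{j-1}-\chi_j)p$ has total mass $\gamma_j+o(1)$ and mass $o(1)$ outside $I_j$. This improves \eqref{boot}, which therefore holds for all $t\ge0$.

By approximation, \eqref{boot} holds for general $u_0$, with curves such that $|\dot{\bar z}_j-\gamma_j|\le C\rho$. This gives the $W^{1,1}$ bound. By \eqref{dec}, for large $t$ each $I_j$ is close to exactly one of the peakons of Theorem \ref{main}, whose amplitude is then $\gamma_j+O(\rho)$. Since $\sum c_j\le P$, the other amplitudes add up to $O(\rho)$. \qed

\subsection{Multipeakons}\label{multi}
A \emph{multipeakon} is a solution $\sum_{i=1}^np_i\varphi(\cdot-q_i)$ with $p_i>0$ and $q_1>\dots>q_n$. Put $\alpha_i=e^{q_{i+1}-q_i}$ and $m_i=p_1+\dots+p_i$. The equations of motion are \cite{DHH,HS}
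\begin{equation}\label{ode}
\dot q_i=\sum_lp_le^{-|q_i-q_l|},\qquad\dot m_i=k\sum_{l\le i<l'}p_lp_{l'}e^{q_{l'}-q_l}.
\end{equation}
For any finite measure $p$ define
$$H_n(p)=\int_{x_1<\dots<x_n}\prod_{i<n}(1-e^{x_i-x_{i+1}})^k\,dp(x_1)\cdots dp(x_n).$$
For multipeakons these quantities appear in \cite{DHH,LS,CQ}. Let the $x_i$ follow characteristics, and let $\Pi$ be the integrand, mass elements included. The logarithmic derivative of $\Pi$ is linear in $p$. Computing the contribution of a unit mass, we find
$$\frac1k\frac{\dot\Pi}\Pi=\int_{x<x_1}e^{x-x_1}dp-R(x_n)+\sum_{i<n}\int_{(x_i,x_{i+1})}\frac{e^{x-x_{i+1}}-e^{x_i-x}}{1-e^{x_i-x_{i+1}}}\,dp(x).$$
In particular $H_n=\prod p_i\prod(1-\alpha_i)^k$ is conserved for $n$-peakons, for any real $b$ (see also \cite[Proposition A.1]{CQ}). In general, with $a_i=e^{x_{i-1}-x_i}$, we obtain
\begin{gather}
\dot H_n=k\sum_{i=1}^{n-1}\int_{x_0<\dots<x_n}\Theta(a_i,a_{i+1})\prod_{j\ne i,i+1}(1-a_j)^k\,dp^{\otimes(n+1)},\label{Hdot}\\
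\Theta(a,a')=a(1-a')^k-a'(1-a)^k+(a'-a)(1-aa')^{k-1}.\notag
\end{gather}
Indeed, the first two terms of $\Theta$ telescope to the two end terms of $\dot\Pi$.

\begin{lemma}\label{scat}
For a multipeakon, $p_i\to c_i$ and $\alpha_i\to0$ exponentially as $t\to+\infty$, with $c_1>\dots>c_n>0$. If $u_0\in Y_+$ tends to its initial datum in $W^{1,1}$, then the first $n$ speeds of $u_0$ tend to $c_1,\dots,c_n$.
\end{lemma}

\begin{proof}
The $p_i$ are bounded below because $H_n$ is conserved. By \eqref{ode}, $\dot m_i$ is comparable to $\alpha_i$. Hence $p_i\to c_i>0$, $\alpha_i$ is integrable and tends to $0$, and $c_i\ge c_{i+1}$. Suppose that $c_j=\dots=c_l$ is a maximal block with $j<l$. Then $m_{j-1}$ and $m_l$ converge exponentially, while $m_j$ and $m_{l-1}$ increase. So $p_j-p_l\le Ce^{-\theta t}$ for some $\theta>0$, and $q_j-q_l$ is bounded, which is absurd. The speeds are thus distinct and the convergence is exponential. The last claim follows from Proposition \ref{wp} and Theorem \ref{train}, applied at a large time.
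\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Let $b>1$, and apply Theorem \ref{main} to $u(-t,-x)$. By tightness $\|u(t)\|_{H^1}$ is bounded below, so \eqref{mean} gives $N\ge1$. By tightness again, the first peakon carries all the mass. Thus, as $t\to-\infty$, $u(t)$ approaches the translates of $P\varphi$ in $W^{1,1}$. We apply Theorem \ref{train} with $n=1$ from initial times tending to $-\infty$. It shows that $u(0)$ is a translate of $P\varphi$.

Let now $b\le1$, and take a two-peakon with $p_1(0)=p_2(0)$. If $b=1$, then the $p_i$ are constant and $\dot q_1=\dot q_2$. If $b<1$, then $(1-\alpha_1)^{1-b}$ is proportional to $p_1p_2$, which is maximal at $t=0$. In both cases $q_1-q_2$ is bounded on $\R$ and $\dot q_1\ge P\alpha_1(0)$. So $x=q_1$ gives the counterexample. \qed

\section{Convergence on the whole line}\label{s5}

\subsection{Generic data and the integrable cases}
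By Lemma \ref{scat}, for each $m\ge1$ the interior of $\{u_0\in Y_+:P-\sum c_j<1/m\}$ contains all multipeakons. These are dense in $Y_+$, so Baire's theorem gives Theorem \ref{whole}(1).

If $k=1$ or $k=2$, then $\Theta\equiv0$. By \eqref{Hdot} and approximation, all the $H_n$ are conserved. Since $(1-a)^k\ge1-2a$,
$$n!\,H_n(p)\ge n!\,H_n(\tilde p_m)\ge\tilde p_m(\R)^n-C(n,P)\|\varphi*\tilde p_m\|_{H^1}^2 .$$
By \eqref{mean} and \eqref{dec}, it follows that $n!\,H_n\ge(P-\sum c_j)^n$.

On the other hand, $n!\,H_n/P^n$ is the mean of $\prod(1-e^{-d_i})^k$, where the $d_i$ are the gaps between $n$ independent points of law $p(0)/P$. Let $J$ be a bounded interval of probability at least $1-\eps$. More than $n/2$ points fall outside $J$ with probability at most $2^n\eps^{n/2}$. Otherwise at least $n/2-1$ gaps have total length at most $|J|$, and for large $n$ the product is at most $(|J|/(n/2-1))^{k(n/2-1)}$. Hence $\limsup(n!\,H_n)^{1/n}\le2P\sqrt\eps$ for every $\eps>0$. So $\sum c_j=P$, which is Theorem \ref{whole}(2).

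\subsection{Triple collisions}
From now on $b\notin\{2,3\}$. In a collision of three peakons, the fastest one can then lose or gain almost the whole amplitude of the slowest one. Both lemmas of this subsection are proved in the appendix.

\begin{lemma}\label{three}
For each $\lambda\in(0,1)$ there is $\sigma(\lambda)\in(0,1/4)$ with the following property. Let $\beta/v$ lie in a compact subset of $(0,\sigma(\lambda)]$, let $v/c>0$ be small enough in terms of this subset, and let $|g|\le\lambda\beta$. Then some three-peakon has speeds $c>v>\beta$ at $t=-\infty$ and speeds $c'>v'>\beta'$ at $t=+\infty$, where
\begin{equation}\label{rel}
c'=c-g,\qquad v'+\beta'=v+\beta+g,\qquad c'v'\beta'=cv\beta .
\end{equation}
\end{lemma}

\begin{definition}
Let $U$ be a multipeakon. A \emph{diagram over $U$} is a motion of finitely many particles on $\R$, for $t\ge0$, with piecewise constant positive speeds. The \emph{old} particles start from $0$ with the asymptotic speeds of $U$. The \emph{new} ones start from distinct points $a_l>0$ with speeds $v_l$. For $t>0$ the trajectories, called lines, cross transversally, two at a time and without effect, except at finitely many \emph{vertices}. At a vertex three lines arrive and leave with the speeds at $-\infty$ and $+\infty$ of some three-peakon. The final speeds are distinct.

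The diagram is \emph{adjustable} if the $a_l$ extend to continuous functions $a_l(\xi)$ of a small parameter $\xi=(\xi_e)$, indexed by the vertices, such that the following holds for each vertex $e$. If $\xi_{e'}=0$ for all earlier vertices $e'$, then these vertices persist in the motion started from the $a_l(\xi)$, and near $e$ the slowest line passes at signed distance $\xi_e$ from the crossing of the other two.
\end{definition}

\begin{lemma}\label{glue}
Given an adjustable diagram over $U$, there are $\xi^\Lambda\to0$ as $\Lambda\to+\infty$ with the following property. For the multipeakon with datum $U(0)+\sum v_l\varphi(\cdot-\Lambda a_l(\xi^\Lambda))$, the amplitudes at time $\Lambda t$ converge to the speeds of the diagram at time $t$, for almost every $t>0$. Its asymptotic speeds converge to the final speeds of the diagram.
\end{lemma}

\subsection{A peakon that forms and disappears}

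\begin{proposition}\label{stage}
There is $\kappa>0$ such that for each $\delta\in(0,1/4)$ there is $s(\delta)>0$ with the following property. Let $U$ be a multipeakon with $1\le P\le2$ and asymptotic speeds $s(\delta)\ge c_1>\dots>c_M$, and let $s'>0$. Then there is an adjustable diagram over $U$ in which $\sum v_l\le4\delta$, some line reaches a speed larger than $\kappa$, and all final speeds are less than $s'$.
\end{proposition}

\begin{proof}
Set
$$\sigma_1=\tfrac12\sigma(\tfrac12),\qquad\kappa=\frac{\sigma_1}{200},\qquad\sigma_2=\sigma\Bigl(\frac1{1+\delta/2}\Bigr),\qquad s(\delta)=\frac{\delta^2\sigma_2}{10}.$$
Choose $\vartheta\in(0,1/2)$ with $\vartheta c_1<s'$. Choose $a>2$ so large that the old lines traverse the zone $|x-a|\le2$ one after the other, whatever their speeds in $[\vartheta c_i,c_i]$ inside it. Let $t_1$ be a time by which they have all left the zone. We then take $T$ large, and finally $n$ large. The constants in $O(\cdot)$ do not depend on $T$ or $n$. We use the notation of \eqref{rel} at each vertex.

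\emph{Step 1: slowing down the old lines.} Through each point $(t_1,a+l/n)$, $1\le l\le n$, draw a line of speed $\eps$ (first family) and a line of speed $\sigma_1\eps$ (second family), where $n\eps(1+\sigma_1)=\delta$. Follow these lines backward in time.

For $i=M,\dots,1$, let $S_i$ be the sum of the speeds of the lines being followed when they reach the $i$th old line. Thus $S_M=\delta$. Put a vertex at each of these intersections, from left to right. The line being followed is the outgoing line $v'$, and we choose
$$g=(1-\vartheta)c_iv'/S_i,\qquad\beta=(1+\delta)g .$$
Since $c/c'=1+O(1/n)$, \eqref{rel} gives
$$v=\frac{v'-\beta-g}{1-\beta c/(v'c')}=v'-\frac g{1-\beta/v'}+O(n^{-2}).$$
We then follow both lines $v$ and $\beta$ backward.

If $S_i\ge\delta$, then $\beta/v'\le\delta\sigma_2/5$. So Lemma \ref{three} applies and $0\le v+\beta-v'\le\delta g$. By induction $\delta\le S_i\le\delta+\delta P$, and the lines that reach $t=0$ have total speed at most $3\delta$. The $i$th old line leaves the zone with speed $\vartheta c_i$.

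We call the outgoing lines $\beta'$ the \emph{debris}. Their total speed is at least $\sum g=(1-\vartheta)P\ge1/2$. Each of the $2n$ initial lines generates a binary tree of vertices. A debris line is thus labelled by its family, by $l$, and by a node $\tau$ of the tree. Up to the factor $c/c'$, the above formulas are homogeneous in $v'$. So there are numbers $h_\tau>0$, independent of $n$, with $\sum h_\tau\ge2/5$, such that the debris line $(l,\tau)$ of the first family has speed $h_\tau/n+O(n^{-2})$ and position
$$a+(l+h_\tau t)/n+O(1/n),\qquad t_1\le t\le2T.$$
The same holds in the second family with $\sigma_1h_\tau$ in place of $h_\tau$.

\emph{Step 2: the large peakon.} Start one more line from $a-1$ with speed $1/T$. Its speed will never fall below $1/T$. It therefore crosses the debris lines of the first family with $l$ even and $l\le n/2$ at times in $[3T/4,2T]$. Put vertices at these successive crossings, with this line as $c$ and the debris as $v$. Take $g=-\sigma_1v/4$ until the speed exceeds $\kappa$, then $g=\sigma_1v/4$ until it is below $2/T$, and then stop. There are enough crossings, since the sum of $\sigma_1v/4$ over them is at least $\sigma_1/40-o(1)>4\kappa$.

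Each of these vertices needs a slow line with $\beta$ close to $\sigma_1v$. Suppose that the vertex lies on the line $(l,\tau)$ at time $t$, and let $l'=l+\lfloor(1-\sigma_1)h_\tau t\rfloor\le n$. The line $(l',\tau)$ of the second family passes within $O(1/n)$ of the vertex. For fixed $\tau$, the time $t$ increases with $l$ up to an error $O(T/n)$. As $l$ is even, the map $l\mapsto l'$ is one-to-one.

Join the vertex by a segment to the position of the line $(l',\tau)$ at time $T/2$. This changes the speed of that line by $O(1/(nT))$, so that $\beta=(1+O(1/T))\sigma_1v$. We realize the change of speed by a further vertex, at which the debris line is the fastest one. There $g=O(1/(nT))$ is imposed, and we take $\beta=4|g|$ and $v=\beta/\sigma_1$. These two slow lines are continued back to $t=0$.

Lemma \ref{three} applies at all the vertices of this step, with $\lambda=1/2$. The step adds $O(1/T)$ to $\sum v_l$. The final speeds are the $\vartheta c_i$, one speed below $2/T$, and speeds of size $O(1/n)$.

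\emph{Step 3: general position and adjustability.} Each vertex was put at the intersection of two lines already drawn. Four more lines were drawn from it, among them the slowest incoming one. By \eqref{rel}, their speeds are non constant analytic functions of two parameters, and Lemma \ref{three} allows these parameters to vary in an open set.

At each step we change the parameters by an arbitrarily small amount, so that the new speeds differ from all previous ones. We also require the new lines to avoid, apart from their own vertex, all intersection points of the previous lines (extended indefinitely) and the axis $t=0$. The $2n+1$ lines that do not come from a vertex are moved slightly in the same way. All other crossings are then binary, and $g\ne0$ at the further vertices of Step 2. So we have a diagram.

To define $a_l(\xi)$, repeat the construction in the same order and with the same speeds, but draw the slowest incoming line at signed distance $\xi_e$ from each vertex $e$. The starting points depend affinely on $\xi$, and every vertex with $\xi_e=0$ remains exact. Hence the diagram is adjustable.
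\end{proof}

\begin{proof}[Proof of Theorem \ref{whole}(3)]
Let $\delta_j=2^{-j-3}$. By Theorem \ref{train}, there is a multipeakon $U_1$ with $P=1$ and speeds less than $s(\delta_1)$. Given $U_j$, Proposition \ref{stage} and Lemma \ref{glue} give $U_{j+1}$ by adding to $U_j(0)$ peakons of total amplitude at most $4\delta_j$. We can make its speeds less than $\min(s(\delta_{j+1}),1/j)$. There are then times $t_j'>t_j>j$ and a point $r_j$ with
$$U_{j+1}(t_j,r_j)>\kappa,\qquad\sup_{|x|\le3t'_j}U_{j+1}(t_j',x)<1/j .$$
By \eqref{ode}, $U_{j+1}\to U_j$ locally uniformly as $\Lambda\to\infty$. So we can keep all the inequalities obtained at earlier steps.

Since $\sum4\delta_j<1$, the data $U_j(0)$ converge in $W^{1,1}$ to some $u_0\in Y_+$ with $P\le2$. Its solution satisfies $u(t_j,r_j)\ge\kappa$, and $u(t'_j,x)\le1/j$ for $|x|\le3t_j'$. By Theorem \ref{main}, the second property forces $N=0$.
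\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{key}}
Assume first that $u$ is smooth, and put $\lambda(t)=L(t,z(t))$. By \eqref{tilde} and Lemma \ref{mono}, $|\nu-\tilde\mu|\le\eta/50$ on $(-\infty,\zeta]$. Hence $X(\eta/8)<\zeta$, $p((z,\zeta])\le3\eta$ and $\lambda(t_0)\ge(K-3)\eta$.

We assume that $\lambda\ge K_0\eta$ on $[t_0,T]$, and we prove (a)--(c) together with $\lambda(T)\ge c\lambda(t_0)$. The constants $c,C$ depend only on $b$, and $K_0$ is taken large in terms of them. For $K$ large in terms of $K_0$, a continuity argument in $T$ then removes the assumption.

Since $e^{z-\zeta}\lambda\le\ell$, we have $Pe^{z-\zeta}\le\eta/K_0$ and $\zeta-z\ge\log K_0$. By \eqref{comp}, on $I=[z,z+A+3]$,
\begin{equation}\label{zone}
e^{-A-3}\lambda\le L\le\lambda+3\eta,\qquad R\le4\eta,\qquad|\nu|\le2\eta,\qquad\chi\ge1/2 .
\end{equation}

\emph{Step 1: the mass ahead.} For $m\in[\eta,2\eta]$, \eqref{comp} gives $L(X(m))\ge e^{z-X(m)}(\lambda-\eta)$. By Jensen's inequality, $\dot z\ge\lambda-\eta$. Also $V(z+A)\le e^{-A}\lambda+3\eta$, so $(k+2)V(z+A)\le\dot z/2$. Then \eqref{right} gives
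\begin{equation}\label{kato}
G(t,z+A)+\frac12\int_{t_0}^t\dot z\,\tilde R(z+A)\le\eps .
\end{equation}
In particular $\nu(z+A+1)\le3\eps<\eta/8$. So $z\le X(m)\le z+A+1$ for $m\in[\eta/8,\eta]$. With \eqref{zdot} and \eqref{zone}, this gives (a). Setting $d=X(\eta/2)-X(3\eta/4)$ and $\bar\lambda=L(\bar z)$, we also get
\begin{equation}\label{drift}
|\dot{\bar z}-u(\bar z)|\le C_1\bar\lambda d .
\end{equation}

\emph{Step 2: the width of the front.} Let $a=1-\nu/\eta$. For $x\in I$ with $x>X(\eta)$, the identity $D\nu=kLR$ gives
$$Df(x)=\int_{X(\eta)}^x\Bigl[-\frac k\eta LR+a(R-L)\Bigr]dx'.$$
Here $0\le a\le3$, and $L(x)-L(x')\le e^{A+3}R(x')$ by \eqref{comp}. Since $K_0$ is large,
$$Df+(L-R)f\le\int_{X(\eta)}^x\Bigl(C-\frac{kL}\eta\Bigr)R\,dx'\le-\frac{c\lambda}\eta\int_{X(\eta)}^xR\,dx'.$$
We differentiate $f^k\psi\,dp$ along each characteristic. Once $f$ vanishes on a characteristic it stays zero, so the case $k<1$ causes no difficulty. The derivative of $\psi$ contributes at most $C\dot z\tilde R(z+A)$. With \eqref{kato} we obtain
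\begin{equation}\label{core}
\F(t)+c\int_{t_0}^t\mathcal D\le C\varrho\eta,\qquad\mathcal D=\frac\lambda\eta\int_{X(\eta)}^{z+A+2}f^{k-1}\Bigl(\int_{X(\eta)}^xR\Bigr)dp(x).
\end{equation}
This proves the first half of (b). Note that $\F(t_0)\le C\eta$, so $\varrho\le C$.

On $[X(\eta),X(\eta/4)]$ we have $R\ge c\eta$. On $[X(\eta/2),X(\eta/4)]$, which has mass $\eta/4$, we have $f\ge d/4$. Hence $\F\ge c\eta d^k$ and $\mathcal D\ge c\lambda\eta d^k$, and
\begin{equation}\label{width}
\sup d^k+\int_{t_0}^T\lambda d^k\le C\varrho .
\end{equation}

\emph{Step 3: the mass behind.} For $x_2<x_1<x$, write $\alpha_i=e^{x_i-x}$ and $s_i=1-\alpha_i$. When $x$ and $x_i$ follow characteristics,
$$\frac1k\frac d{dt}\log\bigl(s_i^k\,dp(x_i)\bigr)=(L-R)(x_i)+\frac{\alpha_i}{s_i}\bigl(u(x)-u(x_i)\bigr).$$
The mass to the right of $x$ contributes nothing to this expression. A unit mass at $x_2$ contributes $s_1\alpha_2/\alpha_1$ for $i=1$. A unit mass at $x_1$ contributes $-(1-\alpha_1^2)\alpha_2/(\alpha_1s_2)$ for $i=2$. Therefore
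$$D\Gamma=kr,\qquad r(x)=\iint_{x_2<x_1<x}\frac{\alpha_2}{\alpha_1}s_1\bigl[(1+\alpha_1)s_2^{k-1}-s_1^k\bigr]dp\,dp .$$
The bracket is at least $\alpha_1$ if $k\le1$, and at least $2\alpha_1s_2^{k-1}$ if $k>1$. In both cases
$$r\ge r_0:=\iint_{x_2<x_1<x}\alpha_2s_1^b\,dp\,dp .$$
The function $e^xr_0$ is non decreasing, and $|\partial_xr_0|\le CP^2$. Also $\Gamma-\nu$ lies between $\min(k,1)L$ and $\max(k,1)L$. So $\Gamma$ is comparable to $\lambda$ on $[z,z+C]$.

\emph{Case $k\le1$.} Let $\hat\Gamma$ and $\hat r$ be the means of $\Gamma(X(m))$ and $r(X(m))$ over $m\in[\eta/2,3\eta/4]$. Then
$$\frac{d\hat\Gamma}{dt}=k\hat r-\frac{4k}\eta\int_{X(3\eta/4)}^{X(\eta/2)}LR\,W_x\,dx.$$
Since $(1-\alpha e^{-d})^k-(1-\alpha)^k\le C\alpha d^k$ for $\alpha\in[0,1]$, the increasing function $W$ varies by at most $C\lambda d^k$ on this interval. Hence, with $h=d$,
\begin{equation}\label{back}
\frac{d\hat\Gamma}{dt}\ge\frac k8\hat r-C\lambda^2h^k,\qquad\int_{t_0}^T\lambda h^k\le C\varrho,\qquad|\hat\Gamma-\Gamma(\bar z)|\le C\lambda\varrho^{1/b}.
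\end{equation}

\emph{Case $k>1$.} Let $h$ solve $\dot h=\bar\lambda(h/8-C_1d)$ with $h(T)=0$. Then $0\le h\le8C_1\sup d$. Integrating $\frac d{dt}h^k\ge\bar\lambda(ch^k-Cd^k)$ gives $\int\lambda h^k\le C\varrho$. Set $Z=\bar z+h$, $\hat\Gamma=\Gamma(Z)$ and $\hat r=r(Z)$. Since $0\le W_x\le kL$, the last two bounds in \eqref{back} hold. For the first one, note that
$$\frac{d\hat\Gamma}{dt}=k\hat r-(\dot Z-u(Z))\,W_x(Z).$$
Let $s_0=1-e^{-h}$. From \eqref{drift}, $u_x\ge-u$ and $u(\bar z)\le\frac54\bar\lambda$, we get $\dot Z-u(Z)\le\bar\lambda(\frac h8+\frac54s_0)$. If $h>1$ this suffices. If $h\le1$, it gives $\dot Z-u(Z)\le\frac32\bar\lambda s_0$.

Let $d\pi=e^{x-\bar z}dp$ on $\{x<\bar z\}$. This measure has mass $\bar\lambda$, and $s=1-e^{x-Z}\ge s_0$ on its support. We have
$$\frac{W_x(Z)}k\le e^{-h}\int s^{k-1}d\pi+3\eta h^{k-1},\qquad\hat r\ge2e^{-h}\iint_{x_2<x_1}s_1s_2^{k-1}d\pi\,d\pi .$$
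For $s_0\le s_1\le s_2$, Young's inequality gives $s_0(s_2^{k-1}+s_1^{k-1})\le\frac76s_1s_2^{k-1}+Cs_0^k$. Therefore
$$\tfrac32\bar\lambda s_0e^{-h}\int s^{k-1}d\pi=\tfrac32e^{-h}\iint_{x_2<x_1}s_0(s_2^{k-1}+s_1^{k-1})\,d\pi\,d\pi\le\tfrac78\hat r+C\lambda^2h^k,$$
and \eqref{back} holds in this case too.

In both cases $\hat\Gamma$ is comparable to $\lambda$. So \eqref{back} gives $\hat\Gamma(T)\ge e^{-C\varrho}\hat\Gamma(t_0)$. This yields $\lambda(T)\ge c\lambda(t_0)$. Since $T$ can be replaced by any earlier time, it also yields the second half of (b).

\emph{Step 4: proof of (c).} Constants may now depend on $P,\eta,B,J$. By \eqref{back}, $\int\hat r\le C$. In both cases $r_0(\bar z)\le C(\hat r+d^k)$, so $\int r_0(\bar z)\le C$.

If $J\subset(-\infty,0)$, then $p(\bar z+J)^2\le Cr_0(\bar z)$. If $J\subset[s,\infty)$ with $s>0$, let $J'=[\bar z+s,z+A+2]$. For $x\in J'$ we have $s/4\le f\le C$ and $\int_{X(\eta)}^xR\ge cs\,p((x,z+A+2])$. So $p(J')^2\le C\mathcal D$, while $\tilde p(\bar z+J)\le p(J')+C\tilde R(z+A)$. With \eqref{kato} and \eqref{core}, this bounds the second term of (c). The third term is bounded by \eqref{drift} and \eqref{width}.

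For the first term, apply \eqref{left} to $\zeta'=\bar z-B$. Its bracket is at most $Pe^{1-B}+p((x,\bar z-1])$. By (a), for $B$ large,
$$\dot\mu_*'\le-\eta L(\bar z-B)+Cr_0(\bar z),$$
and we integrate in time.

\emph{Step 5: general solutions.} Approximate $u(t_0)$ by smooth data. The quantiles converge boundedly for almost every $m$, so $z$ and $\bar z$ converge uniformly. The quantities $G,V,\F,\Gamma$ converge, and $\ell$ is upper semicontinuous. The strict hypotheses therefore hold for the approximations, and (a) and (b) pass to the limit. So does (c), by lower semicontinuity, after enlarging $J$ slightly and increasing $B_0$ by one. \qed

\subsection{Proof of Lemma \ref{three}}
The last two relations in \eqref{rel} follow from the first and from the conservation of $P$ and $H_3$. By scaling we assume $P=1$.

In the variables $(\alpha_1,\alpha_2,p_1,p_2,p_3)$, the system \eqref{ode} is polynomial. At the equilibrium $(0,0,\beta,v,c)$ its eigenvalues are $v-\beta$, $c-v$, $0,0,0$. Its unstable manifold is locally a graph over $(\alpha_1,\alpha_2)$. By Lemma \ref{scat}, the three-peakons with incoming speeds $c,v,\beta$ form the part $\alpha_1,\alpha_2>0$ of this manifold. This set is connected, and $c'$ is continuous on it. It thus suffices to find one solution with $c-c'\ge\lambda\beta$ and one with $c-c'\le-\lambda\beta$.

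Take $p_1=p_2=p_3=1/3$ at $t=0$, with small gaps $d_i=q_i-q_{i+1}$. On bounded time intervals,
$$\dot m_i=km_i(1-m_i)+O(d_1+d_2),\qquad\dot d_i/d_i=2m_i-1+O(d_1+d_2).$$
Without the error terms, $m_i/(1-m_i)=2^{2i-3}e^{kt}$ and $d_i^km_i(1-m_i)$ is constant. Then $p_1\to1$ as $t\to+\infty$, and $p_1p_2d_1^k+p_2p_3d_2^k+p_1p_3(d_1+d_2)^k$ tends to $\Phi(d_1(0),d_2(0))$, where
$$\Phi(d_1,d_2)=\tfrac29\bigl[\tfrac34d_1^k+(\omega d_1+d_2)^k\bigr],\qquad\omega=4^{-1/k}.$$
To control later times, note that $|\Theta(a,a')|\le3(1-aa')^k$, that $\Theta(a,0)=0$, and that $\Theta$ is uniformly Lipschitz in $a'\in[0,1/2]$. So $|\Theta(a,a')|\le Ca'(1-aa')^k$, and \eqref{Hdot} gives
$$|\dot H_2|/H_2\le Cp_2\alpha_1\le C\dot p_1/p_1 .$$
Let $H_2^\pm$ be the limits of $H_2$ at $\pm\infty$, and let $d_i$ now denote the initial gaps. Using also the reflection symmetry, we find that as $d_1+d_2\to0$,
$$H_2^+=(1+o(1))\Phi(d_1,d_2),\qquad H_2^-=(1+o(1))\Phi(d_2,d_1).$$
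As $\tau\to0$,
$$\Phi(1,\tau)-\Phi(\tau,1)=\tfrac29k(\omega^{k-1}-\omega)\tau-\tfrac16\tau^k+O(\tau^2).$$
This is equivalent to $-\tau^k/6$ if $k<1$. It is equivalent to a non zero multiple of $\tau$ if $k>1$ and $k\ne2$. In both cases it has a constant sign, and modulus at least $(1-o(1))\tau^k/6$.

Let first $\beta/v$ and then $v$ be small. Let $d_1^k$ run through $[v,9v]$, with $d_2$ determined by $H_3=cv\beta$. Then $(d_2/d_1)^k=O(\beta/v)$, and $H_2^-$ runs from about $2v/9$ to about $2v$. By continuity, $H_2^-=cv+c\beta+v\beta$ for some $d_1$. For this solution the incoming speeds are $c,v,\beta$, because their elementary symmetric functions are $1,H_2^-,H_3$.

Here $d_1^k/v$ is close to $9/2$ and $d_2^k/\beta$ is close to $6$. So $|H_2^+-H_2^-|\ge\frac{1+\lambda}2\beta$. Moreover $c-c'=H_2^+-H_2^-+O(v^2)$, since $H_2^+=c'(1-c')+v'\beta'$ and similarly for $H_2^-$. Exchanging the roles of $d_1$ and $d_2$ gives the opposite sign. \qed

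\subsection{Proof of Lemma \ref{glue}}
Consider any sequence $\Lambda\to\infty$ with small parameters $\xi^\Lambda$. The conserved product $\prod p_i\prod(1-\alpha_i)^k$ is bounded below. So the $p_i$ are bounded below, and $\int_0^\infty\alpha_i\,dt\le C$ by \eqref{ode}. The $m_i$ are monotone. Along a subsequence, $p_i(\Lambda t)\to P_i(t)$ and $q_i(\Lambda t)/\Lambda\to Q_i(t)$, with $\dot Q_i=P_i$. The sum $P_1+\dots+P_i$ is constant while $Q_i>Q_{i+1}$. We use two further facts.

(i) \emph{Binary crossings have no effect.} Suppose that $Q_i$ and $Q_{i+1}$ stay away from the other lines. Then $p_i+p_{i+1}$ and $p_ip_{i+1}(1-\alpha_i)^k$ vary by $O(e^{-c\Lambda})$. So the set $\{P_i,P_{i+1}\}$ is constant almost everywhere. Since $P_i$ is non decreasing and $Q_i\ge Q_{i+1}$, the two speeds are exchanged exactly when the lines meet.

(ii) \emph{Separated groups move freely.} Consider a group of consecutive peaks that stays at distance $c\Lambda$ from the others for a time $O(\Lambda)$, or the whole system for all later times. Let $\alpha$ be the largest $\alpha_i$ in the group. Up to exponentially small terms, $\dot p_i=O(\alpha)$ and $\dot\alpha_i/\alpha_i=p_{i+1}-p_i+O(\alpha)$. Suppose that the amplitudes start near distinct values in monotone order. By continuity, as long as $\alpha$ is small, the $\alpha_i$ all increase or all decrease at an exponential rate, and the amplitudes vary by $O(\sup\alpha)+o(1)$.

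Applied to the old peaks at a large fixed time, (ii) shows that the old lines leave the origin with the right speeds. Applied after the last crossing, it gives the convergence of the asymptotic speeds. It remains to choose $\xi^\Lambda$ so that the vertices $e_1,\dots,e_m$, ordered by their times $t_1\le\dots\le t_m$, are crossed as prescribed.

Fix $\tau>0$ so small that no other line comes near the lines of $e_i$ for $|t-t_i|\le\tau$. Then fix $\rho\ll\tau$ and let $\mathcal Q=[-\rho,\rho]^m$. For large $\Lambda$ we construct continuous functions $F_i$ on $\mathcal Q$ with two properties. First, $\pm F_i\ge0$ on the face $\xi_i=\pm\rho$. Second, if $\xi^\Lambda\in Z_i:=\{F_1=\dots=F_i=0\}$, then $\xi^\Lambda_1,\dots,\xi^\Lambda_i\to0$, and every limit motion crosses $e_1,\dots,e_i$ as prescribed. The Poincar\'e--Miranda theorem then gives $Z_m\ne\emptyset$, which proves the lemma.

Suppose that $F_1,\dots,F_{i-1}$ are constructed, with $Z_0=\mathcal Q$. Let $\Sigma$ be the three-peakon attached to $e_i$. Let $\alpha_1^*,\alpha_2^*$ be its values of $\alpha_1,\alpha_2$ at a very negative time. We number the three peaks that approach $e_i$ by $1,2,3$. By induction and (i), their amplitudes at time $\Lambda(t_i-\tau)$ are $(\beta,v,c)+o(1)$, uniformly on $Z_{i-1}$. Let $t^*$ be the first later time at which $\max(\alpha_1/\alpha_1^*,\alpha_2/\alpha_2^*)=1$. By (ii), both $\alpha_1$ and $\alpha_2$ have positive derivatives up to $t^*$. So $t^*$ and
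$$F_i=(\alpha_2/\alpha_2^*-\alpha_1/\alpha_1^*)(t^*)$$
are continuous on $Z_{i-1}$.

If $\xi_i^\Lambda$ has a positive limit, then by adjustability the rear pair meets first, and $F_i\to1$. If the limit is negative, then $F_i\to-1$. We extend $F_i$ by Tietze's theorem, first to the two faces with the required signs and then to $\mathcal Q$.

If $\xi^\Lambda\in Z_i$, then $\xi_i^\Lambda\to0$ and $(\alpha_1,\alpha_2)(t^*)=(\alpha_1^*,\alpha_2^*)$. Seen from the time $t^*$, the three peaks converge along a subsequence to a three-peakon. By (ii), this limit stays near the equilibrium $(0,0,\beta,v,c)$ for $t\le0$ and tends to it exponentially as $t\to-\infty$. It thus lies on the local unstable manifold, which is a graph over $(\alpha_1,\alpha_2)$. Hence it is $\Sigma$, up to translations. By (ii) again, the three lines leave with the outgoing speeds of $\Sigma$. This completes the induction. \qed

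\end{document}
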